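# The kinetic equation for the mean flow of the randomly kicked 2D Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Navier–Stokes equations on $\mathbb T\times\mathbb R$ with small viscosity $\nu$. The fluid starts from a stable monotone shear flow and is kicked with amplitude $\varepsilon\nu^{1/3}$ once every $\nu^{-1/3}$ units of time. The kicks have zero streamwise average, and $\varepsilon$ is small but independent of $\nu$, so the Reynolds stress has the same order in $\nu$ as the viscous stress. We prove that the flow stays within $O(\varepsilon\nu^{1/3})$ of an evolving monotone shear flow for all time. For independent, identically distributed, centered kicks, we prove that it converges on the time scale $\nu^{-1}$ to a solution of the nonlinear kinetic equation of Bouchet, Nardini and Tangarife. The eddy–eddy interactions carry no small power of $\nu$ in this scaling. We show that they nevertheless exert no net force on the mean flow.

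## 1. Introduction

On $\mathbb T\times\mathbb R$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$, let $V$ solve the kicked Navier–Stokes equations

$$
\begin{cases}
\partial_tV+V\cdot\nabla V+\nabla P-\nu\Delta V=\varepsilon\nu^{1/3}\sum_{j\ge0}\delta_{t_j}(t)\,\nabla^\perp\Delta^{-1}g_j,\\
\nabla\cdot V=0,\qquad V|_{t=0^-}=(b_{in}(y),0),\qquad t_j=j\nu^{-1/3}.
\end{cases}\tag{1.1}
$$

Here $\nabla^\perp=(-\partial_y,\partial_x)$. A bar denotes the average in $x$, a prime denotes $\partial_y$, and $\overline{g_j}=0$. Write $V=(U(t,y)+u,v)$ with $\overline u=\overline v=0$. The vorticity is $-U'+\omega$, and between kicks

$$
\begin{cases}
\partial_tU=\nu U''+\overline{v\omega},\qquad \overline{v\omega}=-\partial_y\overline{uv},\\
\partial_t\omega+U\partial_x\omega-U''v+(u\partial_x\omega+v\partial_y\omega)_{\neq}=\nu\Delta\omega,\\
(u,v)=\nabla^\perp\psi,\qquad\Delta\psi=\omega,
\end{cases}\tag{1.2}
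$$

where $f_{\ne}=f-\overline f$. At time $t_j$, $\omega$ jumps by $\varepsilon\nu^{1/3}g_j$ and $U$ is continuous. Without kicks, $U=b(\nu t,y)$ with $b(\tau)=e^{\tau\partial_y^2}b_{in}$.

The kicks supply energy at a rate of order $\varepsilon^2\nu$, and they reach the mean flow only through the Reynolds stress $\overline{uv}$. Our purpose is to find a closed equation for $U$ as $\nu\to0$.

### 1.1. Historical comments

The usual way to close (1.2) is to delete the eddy–eddy term $(u\partial_x\omega+v\partial_y\omega)_{\neq}$. This quasilinear approximation underlies the stochastic structural stability theory of Farrell–Ioannou [FI] and the cumulant expansion of Marston–Conover–Schneider [MCS].

Bouchet–Nardini–Tangarife [BNT] argued by formal stochastic averaging that the approximation becomes exact for weak forcing and dissipation. In their kinetic equation, the mean flow is driven by the average Reynolds stress of the Euler equation linearized at the current profile. Woillez–Bouchet [WB] studied this stress through the pseudomomentum balance. A derivation of the kinetic equation from the Navier–Stokes equations, in a regime where the Reynolds stress moves the profile by an amount independent of $\nu$, has remained open to our knowledge.

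The unforced stability theory indicates the difficulty. Linear inviscid damping for monotone flows was proved by Wei–Zhang–Zhao [WZZ]. Couette flow is nonlinearly stable under Gevrey perturbations [BM, BMV] and under Sobolev perturbations of size $\varepsilon\nu^{1/3}$ [MZ, WZ]. For general stable monotone flows on $\mathbb T\times\mathbb R$, Li–Zhao [LZ] obtained stability at size $\varepsilon\nu^{1/2}$ in a critical space, by means of a time-dependent wave operator. An input of order $\nu$, accumulated over the enhanced dissipation time $\nu^{-1/3}$, produces vorticity of size $\nu^{1/3}$. The kinetic regime therefore lies at the limit of the known Sobolev theory.

Two results on forced flows are closest to ours.

- Arbon–Bedrossian [AB] proved an averaging principle near Couette flow in a channel. They allow white noise of amplitude $\nu^{5/6+}$ on the nonzero modes for times of order $\nu^{-1}$, and of amplitude $\nu^{3/4+}$ on shorter time scales.
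- Masmoudi–Raees–Zhao [MRZ] proved stability of Couette flow under slowly varying forces of size $\nu^{2/3}|\log\nu|^{-1/2}$.

In both works, the mean flow generated by the Reynolds stress vanishes as $\nu\to0$. The variance injected per unit time in (1.1) is that of a white noise of amplitude $\varepsilon\nu^{1/2}$. We refer to [KS] for this classical scaling and for the kick model.

### 1.2. Main results

**Assumption 1.1.** There are $c_m,r_0>0$ with the following properties.

- (Monotonicity) $c_m\le b_{in}'\le c_m^{-1}$.
- (Regularity and decay) $b_{in}''\in W^{1,1}$, $\langle y\rangle^{1/2}b_{in}''\in H^1$ and $e^{r_0|D_y|}b_{in}''\in L^2$.
- (Stability) For all $\tau\ge0$ and $k\in\mathbb Z\setminus\{0\}$, the Rayleigh operator $\mathcal R_{\tau,k}=b(\tau)-b''(\tau)(\partial_y^2-k^2)^{-1}$ has no eigenvalue, embedded or not.
- (Kicks) Each $g_j$ is real, $\overline{g_j}=0$, and $\|e^{r_0(|D_x|+|D_y|)}g_j\|_{L^2}\le1$.

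Apart from analyticity, the conditions on $b_{in}$ are those of [LZ]. They hold for Couette flow. They also hold for uniformly monotone profiles with $b_{in}''=Ce^{-y^2}$, however large $C>0$ is.

The first theorem uses no randomness.

**Theorem 1.2.** *Under Assumption 1.1 there are $\varepsilon_0,\nu_0,C>0$ such that, for $0<\varepsilon\le\varepsilon_0$, $0<\nu\le\nu_0$ and all $t\ge0$, we have $U'\ge c_m/2$ and*

$$
\|\omega(t)\|_{L^2\cap L^\infty}+\int_t^{t+\nu^{-1/3}}\|v(s)\|_{L^\infty}ds\le C\varepsilon\nu^{1/3},\qquad \|U'(t)-b'(\nu t)\|_{L^2}\le C\varepsilon^2 .
$$

Now let the $g_j$ be independent copies of a random function $g$. For a fixed profile $U$, let $\omega_g$ solve the linearized Euler equation

$$
\partial_t\omega_g+U\partial_x\omega_g-U''v_g=0,\qquad (u_g,v_g)=\nabla^\perp\Delta^{-1}\omega_g,\qquad\omega_g(0)=g.
$$

The kinetic equation is

$$
\partial_\tau U=U''+\varepsilon^2F[U],\qquad F[U]=\mathbb E\int_0^\infty\overline{v_g\omega_g}\,dt,\qquad U|_{\tau=0}=b_{in}.\tag{1.3}
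$$

Equivalently, $F[U]$ is the long-time limit of $\mathbb E\,\overline{v\omega}$ for the linearized Euler equation driven by white noise with the covariance of $g$. This is the drift in [BNT].

**Theorem 1.3.** *Let Assumption 1.1 hold, let the $g_j$ be independent and identically distributed with $\mathbb Eg_j=0$, and let $0<\varepsilon\le\varepsilon_0$. Then (1.3) has a global classical solution $U^{\rm kin}$, unique in the class described in Section 6.2.*

*There is an absolute constant $\alpha>0$ with the following property. For every $T>0$ there are $C_T,c_T>0$ such that, for all small $\nu$,*

$$
\sup_{0\le t\le T/\nu}\Big(\big\|V(t)-(U^{\rm kin}(\nu t),0)\big\|_{L^\infty}+\big\|\operatorname{curl}V(t)+\partial_yU^{\rm kin}(\nu t)\big\|_{L^\infty}\Big)\le C_T\nu^\alpha
$$

*with probability at least $1-2\exp(-c_T\nu^{-1/2})$. The constant $\varepsilon_0$ is independent of $\nu$ and $T$.*

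**Remark 1.4.** Let $\zeta=\int_0^\infty v_g(t,x+tU(y),y)\,dt$. Integration along the shear gives

$$
F[U]=\mathbb E\,\overline{g\zeta}+\tfrac12\,U''\,\mathbb E\,\overline{\zeta^2}.
$$

The displacement $\zeta$ itself depends nonlocally on $U''$, so (1.3) is fully nonlinear.

**Remark 1.5.** The limit differs from the heat flow unless $g=0$ almost surely. Indeed, Section 5.1 shows that $F[U]=-\partial_y\Pi$ with $\Pi\in L^1$ and

$$
\int U'\,\Pi\,dy=\tfrac12\,\mathbb E\int\overline{|\nabla\Delta^{-1}g|^2}\,dy .\tag{1.4}
$$

Thus all the injected energy is transferred to the mean flow.

**Remark 1.6.** We treat bounded kicks, with viscosity of the same order as the energy input and no friction. The theorem does not cover white noise, large $\varepsilon$, or the regime of negligible viscosity emphasized in [BNT]. In particular, it does not contain the white-noise result of [AB].

### 1.3. Main challenges and ideas

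**Stability at amplitude $\nu^{1/3}$.** Since $\partial_y\omega$ has size $\nu^{-1/3}\omega$, we must control $v$ in $L^1$ in time. We therefore use norms of $L^1$ type in frequency, in the coordinate $z=U(t,y)$, as in the changes of variables of [BM, BMV, LZ]. The wave operator of [LZ] controls the nonlocal term at low frequency. The loss of a derivative is absorbed by a radius of analyticity that shrinks with the velocity, a device due to Chemin [Che]. Viscosity restores the radius.

**The curvature of the mean flow.** We need $U''$ to remain bounded, and a direct parabolic estimate loses a factor $|\log\nu|$. A similar loss, and the possibility of avoiding it in a Besov space, is discussed in [MRZ, Remarks 1.4–1.5]. Here the frequencies in the sheared frame concentrate near the lattice $\nu^{-1/3}\mathbb Z$. A family of weights that measure the distance to this lattice removes the logarithm.

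**The eddy–eddy interactions.** A kick displaces the fluid by about $\varepsilon\nu^{1/3}$, while the filaments left by earlier kicks have thickness $\nu^{1/3}$. So we cannot compare the solution with a quasilinear one up to a vanishing error. Instead we use a quadratic corrector, in the spirit of [PSV]. It has negative order, because a wave that unmixes and then mixes again exerts zero total force at every level $y$ (Lemma 5.2). Related cancellations appear in the physics literature, in Dupree's theory of clumps [D] and in the kinetic blocking of point vortices [Cha].

Section 2 introduces the variables and norms. Section 3 contains the linear estimates, and Section 4 proves Theorem 1.2. Section 5 studies the Reynolds stress, and Section 6 proves Theorem 1.3.

**Notations.** We put $\kappa=\nu^{1/3}$, $\langle s\rangle=(1+s^2)^{1/2}$ and $|k,\xi|=(k^2+\xi^2)^{1/2}$. We write $f=\sum_kf_k(z)e^{ikx}$, and $\xi$ is the variable dual to $z$. The Fourier projection onto $|k,\xi|\le N$ is $P_N$. Constants in $\lesssim$ and $\approx$ depend only on $b_{in}$ and $r_0$, and in Section 6 also on $T$.

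## 2. New equations and norms

### 2.1. New equations

For an increasing function $Y(z)$, put $q=Y_z$ and $h=1/q$. On functions with zero average in $x$, define

$$
G_Y=(\partial_zh\partial_z+q\partial_x^2)^{-1},\qquad B_Y=h_z\partial_xG_Y,\qquad\Gamma_Yg=q(z)\,g(x,Y(z)).
$$

For fixed $\nu>0$, the usual energy estimates give a global solution of (1.2), with $\omega$ and $U-b(\nu t)$ continuous in $H^\infty$ between kicks. As long as $\inf U'>0$, let $Y(t,\cdot)$ be the inverse of $U(t,\cdot)$ and set $f=\Gamma_Y\omega$. In the variables $(x,z)$,

$$
\psi=G_Yf,\qquad u=-h\psi_z,\qquad v=\psi_x .
$$

We have $\partial_tU=\nu hh_z+h\overline{vf}$ and $Y_t=-q\,\partial_tU$. Also $q\,\partial_t|_y\omega=f_t+\partial_z(f\partial_tU)$ and $q\,\partial_y^2\omega=\partial_z(h^2f_z+hh_zf)$. The terms containing $\nu hh_zf$ cancel, and (1.2) becomes

$$
f_t+zf_x-B_Yf-\nu f_{xx}-\nu\partial_z(h^2f_z)=\mathcal N,\qquad Y_t=-\nu h_z-\overline{vf},\tag{2.1}
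$$

where

$$
\mathcal N=-\big(\partial_x(uf)+\partial_z(hvf)\big)_{\ne}-\partial_z\big(h\,\overline{vf}\,f\big).
$$

At time $t_j$, $f$ jumps by $\varepsilon\kappa\Gamma_Yg_j$.

A star marks the quantities $Y_*,q_*,h_*,G_*,B_*$ associated with $b(\tau)$, where $\tau=\nu t$ unless stated otherwise. Put $\tilde q=q-q_*$ and $\tilde h=h-h_*$. Then $\tilde q(0)=0$ and

$$
\tilde q_t-\nu\partial_z(h_*^2\tilde q_z)=\partial_zJ,\qquad J=\nu(h^2-h_*^2)q_z-\overline{vf}.\tag{2.2}
$$

### 2.2. Norms and a frequency-localized inequality

We use exponential conjugation as in Combes–Thomas [CT]. Let $\chi_\xi=e^{-\gamma|D_z-\xi|}$, and let $\mathsf a$ be $h_*$, $q_*$ or $h_*^2$. The Fourier kernel of $\chi_\xi\mathsf a\chi_\xi^{-1}-\mathsf a$ is bounded by $C\gamma e^{\gamma|\eta-\eta'|}|\widehat{\mathsf a_z}(\eta-\eta')|$. By Lemma A.1, this operator has norm $O(\gamma)$ on $L^2$. We fix $\gamma>0$ so small that

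$$
\|\chi_\xi(\mathsf a\phi)\|_{L^2}\lesssim\|\chi_\xi\phi\|_{L^2},\qquad \operatorname{Re}\langle\chi_\xi(\mathsf a\phi),\chi_\xi\phi\rangle\gtrsim\|\chi_\xi\phi\|_{L^2}^2 .\tag{2.3}
$$

Call a positive weight $W(k,\xi)$ *moderate* if

$$
W(k,\xi)\le C\langle\xi-\xi'\rangle^Ce^{\gamma|\xi-\xi'|/4}W(k,\xi').
$$

All weights used in norms below are moderate, with uniform constants. Define

$$
[f](k,\xi)=\|\hat f_k\|_{L^2(\xi-1,\xi+1)},\qquad a_f(k,\xi)=\|\chi_\xi f_k\|_{L^2},\qquad\|f\|_W=\sum_k\int W[f]\,d\xi .
$$

We write $X^s$ for the space with weight $\langle\xi\rangle^s$, and $X=X^0$. Then $X\subset L^2\cap L^\infty$. For functions of $z$ alone, $H^{s'}\subset X^s$ if $s'>s+\frac12$.

Since $[f]\lesssim a_f\lesssim e^{-\gamma|\cdot|}*[f]$, we have

$$
\|f\|_W\approx\sum_k\int Wa_f\,d\xi.\tag{2.4}
$$

Minkowski's inequality, followed by the Cauchy–Schwarz inequality on unit intervals, gives the product rule

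$$
\|f\phi\|_W\lesssim\sum_{k,l}\iint W(k+l,\xi+\xi')\,[f](k,\xi)\,[\phi](l,\xi')\,d\xi\,d\xi'.\tag{2.5}
$$

By (2.3)–(2.5) and Lemma A.1, multiplication by $h_*$, $q_*$ or one of their derivatives is bounded in each of these norms.

If $W$ is submultiplicative up to a constant, then $\|\cdot\|_W$ is an algebra norm. Suppose also that $\|\tilde q\|_W$ is small, and that a weight $n(\xi)\ge1$ satisfies $n(\xi+\xi')\lesssim n(\xi)+n(\xi')$. Expanding $1/(q_*+\tilde q)$ in a geometric series gives

$$
\|\tilde h\|_{Wn}+\|h^2-h_*^2\|_{Wn}\lesssim\|\tilde q\|_{Wn}.\tag{2.6}
$$

**Lemma 2.1.** *Let $W$ be moderate.*

*(i) If $\overline f=0$, then $\|G_*f\|_{W|k,\xi|^2}\lesssim\|f\|_W$.*

*(ii) If $\nu\ge0$ and*

$$
f_t+zf_x-\nu f_{xx}-\nu\partial_z(h_*^2f_z)=S,\tag{2.7}
$$

*then for every $k\in\mathbb Z$,*

$$
(\partial_t-k\partial_\xi)a_f+c\nu|k,\xi|^2a_f\le a_S+C\nu r_f.\tag{2.8}
$$

*Here $r_f=\xi^2e^{-\gamma|\xi|/3}\|e^{-\gamma|D_z|/3}f_k\|_{L^2}$, and $\sum_k\int Wr_f\,d\xi\lesssim\|f\|_W$.*

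*Proof.* For (i), test the equation for $\psi=G_*f$ against $\chi_\xi^2\psi_k$. By (2.3),

$$
\|\chi_\xi|k,D_z|\psi_k\|_{L^2}\lesssim\|\chi_\xi|k,D_z|^{-1}f_k\|_{L^2}.
$$

Multiply by $W|k,\xi|$, sum and integrate, and use (2.4).

For (ii), test (2.7) against $\chi_\xi^2f_k$. This gives

$$
\tfrac12(\partial_t-k\partial_\xi)a_f^2+\nu k^2a_f^2+c\nu\|\chi_\xi\partial_zf_k\|_{L^2}^2\le a_fa_S .
$$

Let $a^\flat=\|1_{|D_z|\le|\xi|/2}\chi_\xi f_k\|_{L^2}\le a_f$. Then $\|\chi_\xi\partial_zf_k\|_{L^2}^2\ge\frac14\xi^2a_f(a_f-a^\flat)$. If $|\xi'|\le|\xi|/2$, then $|\xi-\xi'|\ge(|\xi|+|\xi'|)/3$, so $\xi^2a^\flat\le r_f$. Dividing by $a_f$ gives (2.8). The bound on $r_f$ follows from moderateness, since $\gamma/4<\gamma/3$. ∎

### 2.3. Time-dependent weights

For $k\ne0$, set

$$
\mu=\langle\xi/k\rangle^{-3/2},\qquad\mathcal D=\mu+\kappa|k|^{2/3}+\nu|k,\xi|^2,\qquad\sigma=k^2\big(\langle\xi/k\rangle^{1/2}+\kappa^{1/2}\langle\xi/k\rangle\big).
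$$

Let $\ell(\xi)=\min(\langle\xi\rangle,\kappa^{-1})$. For $\kappa=0$ these definitions give $\mathcal D=\mu$, $\ell=\langle\xi\rangle$ and $\sigma=\sigma_0:=k^2\langle\xi/k\rangle^{1/2}$.

For $\kappa>0$ and all $k$, define the subadditive functions

$$
\Theta_0=\max\big(|\xi|,\ \kappa^{-1}|k|^{1/2},\ \kappa^{-1/2}|k|\big),\qquad\Theta=\kappa^{-5}\log(1+\kappa^5\Theta_0).
$$

Because of the logarithm, $e^{\lambda\Theta}$ grows polynomially for fixed $\nu$. The corresponding norms are therefore finite on $H^\infty$. We have

$$
\Theta\le\Theta_0\le2\Theta+\nu|k,\xi|^2,\qquad|k\partial_\xi\Theta|\le\kappa^2\xi^2,\qquad\kappa^2\Theta_0\lesssim\mathcal D\quad(k\ne0).\tag{2.9}
$$

For the first bound, note that $\Theta_0\le\kappa^5\Theta_0^2\le\nu|k,\xi|^2$ when $\kappa^5\Theta_0\ge1$. For the second, $\partial_\xi\Theta$ vanishes unless $|k|\le\kappa^2\xi^2$. For the third, use $\kappa^2|\xi|\le\kappa+\nu\xi^2$ and $\kappa^{3/2}|k|=(\kappa|k|^{2/3})^{3/4}(\nu k^2)^{1/4}$.

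Let $c_*>0$ be a small fixed constant. For small $\nu$, Bernoulli's inequality gives $e^{\lambda\Theta}\ge(1+\lambda\Theta_0/12)^{12}$ when $\lambda\ge c_*\kappa/4$. Hence

$$
e^{\lambda\Theta}\gtrsim\langle k\rangle^3\langle\kappa\xi\rangle^3\qquad\text{if }\lambda\ge c_*\kappa/4.\tag{2.10}
$$

Call $w:\mathbb R\to[1,\infty)$ *slow* if $w(\eta)\le2w(\eta')\langle\eta-\eta'\rangle^{1/8}$. Our main examples are

$$
w_R(\eta)=1+R^{1/8}\min\Big(1,\frac{\operatorname{dist}(\eta,\kappa^{-1}\mathbb Z)}R\Big),\qquad R\ge1.
$$

They are submultiplicative and satisfy $w_R(\eta)\le1+|\eta|^{1/8}$. At the kick times, $w_R(\xi+kt_j)=w_R(\xi)$.

**Lemma 2.2.** *Let $\kappa\ge0$, and let $W$ be moderate and submultiplicative up to a constant. Suppose that $q$ and $\check q$ are each sufficiently close to some $q_*(\tau)$ in $\|\cdot\|_{W\ell}$. Then*

$$
\|G_Yf\|_{W\sigma}\lesssim\|f\|_{W(\mu+\kappa)},\qquad\|(G_Y-G_{\check Y})f\|_{W\sigma}\lesssim\|q-\check q\|_{W\ell^{1/2}}\|G_Yf\|_{W\sigma}.
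$$

*Proof.* We have

$$
G_Y-G_{\check Y}=-G_{\check Y}\big(\partial_z(h-\check h)\partial_z+(q-\check q)\partial_x^2\big)G_Y,\qquad h-\check h=-h\check h(q-\check q).
$$

When $\xi$ is shifted by $\xi'$, the weight $\sigma/|k,\xi|=|k|(\langle\xi/k\rangle^{-1/2}+\kappa^{1/2})$ changes by a factor of at most $C\ell(\xi')^{1/2}$. By (2.5), the middle operator maps $\|\cdot\|_{W\sigma}$ to $\|\cdot\|_{W\sigma|k,\xi|^{-2}}$ with norm $\lesssim\|q-\check q\|_{W\ell^{1/2}}$.

By Lemma 2.1(i), $G_*$ is bounded in the opposite direction. A Neumann series gives the same bound for $G_Y$ and $G_{\check Y}$. Finally, Young's inequality gives $\sigma|k,\xi|^{-2}\lesssim\mu+\kappa^{3/2}$. ∎

## 3. Linear estimates

### 3.1. Wave operator and inviscid decay

We use the following result of Li–Zhao. Their normalization of $b_{in}$ is reached by adding a constant and, if necessary, reflecting.

**Proposition 3.1** ([LZ, Section 2]). *Under Assumption 1.1, for $\tau\ge0$ and $k\ne0$ there are operators $\mathbb D,\mathbb D^1$ such that*

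$$
\mathbb D\,\mathcal R_{\tau,k}=b(\tau)\,\mathbb D,\qquad\int\omega\phi\,dy=\int\mathbb D\omega\;\mathbb D^1\phi\,dy .
$$

*These operators and their commutators with $\partial_y$ are bounded on $L^2$. Their commutators with $\partial_y^2$ are bounded from $H^1$ to $L^2$. All bounds are uniform in $\tau$ and $k$.*

In particular, both operators are bounded on $H^1$ and $H^2$. If $\omega(t)=e^{-ikt\mathcal R_{\tau,k}}\omega_0$, then

$$
\int\omega(t)\phi\,dy=\int e^{-iktb}\,\mathbb D\omega_0\,\mathbb D^1\phi\,dy.
$$

Integration by parts gives $\|\omega(t)\|_{H^{-n}}\lesssim\langle t\rangle^{-n}\|\omega_0\|_{H^2}$ for $n=1,2$. By interpolation, the stream function decays like $\langle t\rangle^{-5/4}$ in $H^{3/4}$.

In the variable $z$ this reads as follows. If $\phi_t+ikz\phi=B_*\phi$ on the mode $k$, with $\tau$ frozen, then

$$
\|B_*\phi(t)\|_{X^{1/5}}\lesssim\|B_*\phi(t)\|_{H^{3/4}}\le C_k\langle t\rangle^{-5/4}\|\phi(0)\|_{H^2}.\tag{3.1}
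$$

### 3.2. Enhanced dissipation and inviscid damping in $L^1_t$

Let $w$ be slow, and let $\lambda(t)$ be Lipschitz with

$$
0\le\lambda\le c_*\kappa,\qquad\dot\lambda\le c_*\kappa^2-\beta(t),\qquad\beta\ge0.
$$

Put $W=w(\xi+kt)e^{\lambda(t)\Theta}$. We also allow $\nu=0$, in which case $W=w(\xi+kt)$ and the term with $\beta$ is omitted.

**Proposition 3.2.** *Let $0\le\nu\le\nu_0$ and $\tau_0\ge0$, and evaluate starred quantities at $\tau_0+\nu t$. If $f$ is a smooth solution with zero $x$-average of*

$$
f_t+zf_x-B_*f-\nu f_{xx}-\nu\partial_z(h_*^2f_z)=S\tag{3.2}
$$

*on $[s_0,s_1]\subset[0,\infty)$, then*

$$
\sup_{[s_0,s_1]}\|f\|_W+\int_{s_0}^{s_1}\big(\|f\|_{W\mathcal D}+\beta\|f\|_{W\Theta}\big)dt\lesssim\|f(s_0)\|_W+\int_{s_0}^{s_1}\|S\|_W\,dt.\tag{3.3}
$$

*Proof.* **Step 1: the equation without $B_*$.** We use ghost multipliers of the kind in [BVW, LZ]. Let

$$
m(s)=\int_{-\infty}^s\langle s'\rangle^{-3/2}ds',\qquad M=1+m(\xi/k)+m(\kappa|k|^{2/3}\xi/k).
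$$

Then $M\approx1$ and

$$
-(\partial_t-k\partial_\xi)M=\mu+\kappa|k|^{2/3}\langle\kappa|k|^{-1/3}\xi\rangle^{-3/2}.
$$

The sum of this expression and $\nu|k,\xi|^2$ is comparable to $\mathcal D$. By (2.9),

$$
(\partial_t-k\partial_\xi)W\le(Cc_*\mathcal D-\beta\Theta)W.
$$

Multiply (2.8) by $MW$, sum in $k$ and integrate. For small $c_*$ and $\nu$, the term with $c_*\mathcal D$ and the error $C\nu\|f\|_W$ are absorbed. This proves (3.3) for solutions of (2.7). So far we have used only that $w$ is moderate.

If $S=0$ in (2.7), multiplying (2.8) by $m(\xi/k)w$ instead gives

$$
\int_s^\infty\|f\|_{w\mu}\,dt\lesssim\|f(s)\|_{w\,m(\xi/k)}+\kappa^2\|f(s)\|_w .\tag{3.4}
$$

Here and below, $w$ in a norm means $w(\xi+kt)$. We also record a consequence of Lemma 2.1(i):

$$
\|B_*f\|_W\lesssim\|f\|_{W\mu|k,\xi|^{-1/2}}.\tag{3.5}
$$

**Step 2: smooth data on one mode.** Let $\mathcal C$ be the best constant in

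$$
\int_s^{s_1}\|f\|_{w\mu}\,dt\le\mathcal C\|f(s)\|_w
$$

over all $s\in[s_0,s_1]$ and all solutions of (3.2) with $S=0$. It is finite by Step 1, (3.5) and Gronwall's inequality. We will bound it uniformly.

Let $f$ be such a solution with $f(s)=\phi_0(z)e^{ikx}$, where $|k|\le N$ and $\|\phi_0\|_{H^4}=1$. Let $\phi$ be the inviscid solution with the same datum and with coefficients frozen at time $s$. Put $\eta=\xi+k(t-s)$. By (3.1),

$$
\|B_*(s)\phi\|_{\langle\eta\rangle^{1/5}}\le C_N\langle t-s\rangle^{-21/20}.
$$

Step 1 with $\nu=0$ therefore gives

$$
\sup_{t\ge s}\|\phi\|_{\langle\eta\rangle^{1/5}}+\int_s^\infty\|\phi\|_{\langle\eta\rangle^{1/5}\mu}\,dt\le C_N.\tag{3.6}
$$

Fix $L\ge1$. Let $f^a=\phi$ on $[s,s+L]$, and continue $f^a$ afterwards by (2.7) with $S=0$. We have $w(\xi+kt)\le2w(ks)\langle\eta\rangle^{1/8}$. Hence (3.6) and Step 1 give $\int\|f^a\|_{w\mu}dt\le C_Nw(ks)$.

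We now estimate the residual of $f^a$ in (3.2). On $[s,s+L]$ it consists of the viscous terms and $(B_*(s)-B_*(t))\phi$. There $\|\phi\|_{H^4}\le C_{N,L}$ by Gronwall's inequality. So this part has $L^1_t\|\cdot\|_w$ norm at most $C_{N,L}\nu\,w(ks)$.

After time $s+L$ the residual is $-B_*f^a$. Separating the cases $|\eta|\le|k|L/2$ and $|\eta|>|k|L/2$ shows that

$$
m(\eta/k-L)\langle\eta\rangle^{1/8}\lesssim L^{-3/40}\langle\eta\rangle^{1/5}.
$$

By (3.4)–(3.6), this part has norm at most $C_N(L^{-3/40}+\kappa^2)w(ks)$. Duhamel's formula now yields

$$
\int_s^{s_1}\|f\|_{w\mu}\,dt\le(C_N+\epsilon\,\mathcal C)\,w(ks),\qquad\epsilon=C_N(L^{-3/40}+\kappa^2)+C_{N,L}\nu.\tag{3.7}
$$

**Step 3: general data.** Write a solution with $S=0$ as $f^0+f^1$, where $f^0$ solves (2.7) with the same datum and no source. Then $f^1$ solves (3.2) with zero datum and source $B_*P_Nf^0+B_*(1-P_N)f^0$.

By Step 1 and (3.5), the second source has $L^1_t\|\cdot\|_w$ norm at most $CN^{-1/2}\|f(s)\|_w$. The first satisfies

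$$
\sum_kw(kt)\|(B_*P_Nf^0)_k\|_{H^4}\le C_N\|f^0\|_{w\mu}.
$$

Applying (3.7) to the first source and the definition of $\mathcal C$ to the second, we obtain

$$
\mathcal C\le C_N+(CN^{-1/2}+C_N\epsilon)\,\mathcal C .
$$

Choose $N$ large, then $L$ large, and then $\nu_0$ small. This gives $\mathcal C\lesssim1$.

**Step 4: conclusion.** By Step 3 and Duhamel's formula, $\int\|f\|_{w\mu}dt$ is bounded by the right side of (3.3). Since $\lambda\Theta\le C_N$ for $|k,\xi|\le N$, (3.5) gives

$$
\|B_*f\|_W\le C_N\|f\|_{w\mu}+CN^{-1/2}\|f\|_{W\mu}.
$$

Apply Step 1 with source $S+B_*f$, and absorb the last term by taking $N$ large. ∎

For a small fixed $c_1\in(0,1)$, define

$$
\langle\!\langle\Phi\rangle\!\rangle(t)=\int_0^te^{-c_1\kappa(t-s)}\Phi(s)\,ds .
$$

Suppose that $f(0^-)=0$ and that $f$ solves (3.2) except for jumps $\phi_j$ at the times $t_j$. Apply Proposition 3.2 and linearity to $e^{c_1\kappa t}f$. The extra source is absorbed because $\mathcal D\ge\kappa$, and we get

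$$
\|f(t)\|_W+\big\langle\!\big\langle\|f\|_{W\mathcal D}+\beta\|f\|_{W\Theta}\big\rangle\!\big\rangle\lesssim\big\langle\!\big\langle\|S\|_W\big\rangle\!\big\rangle+\sup_{t_j\le t}\|\phi_j\|_{W(t_j)}.\tag{3.8}
$$

## 4. Nonlinear stability

Let $K=\varepsilon^{-1/2}$. For each dyadic $R\in[1,\kappa^{-1}]$, define

$$
W=w_R(\xi+kt)e^{\lambda(t)\Theta},\qquad\Psi=\|\psi\|_{W\sigma},\qquad\lambda=c_*\kappa-K\langle\!\langle\Psi\rangle\!\rangle .
$$

The last relation is the locally Lipschitz differential equation $\dot\lambda=-K\Psi+c_1\kappa(c_*\kappa-\lambda)$. While $\lambda\ge0$, the weight $W$ is submultiplicative and (3.8) applies with $\beta=K\Psi$. Set

$$
E=\|f\|_W,\qquad\mathcal G=\|f\|_{W\mathcal D}+K\Psi\|f\|_{W\Theta},
$$

$$
E_0=\|\tilde q\|_{W\ell},\qquad\mathcal G_0=\|\tilde q\|_{W\ell(\kappa+\nu\xi^2+K\Psi\Theta)} .
$$

All these quantities depend on $R$. The bootstrap hypotheses are that, for every such $R$,

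$$
E+\langle\!\langle\mathcal G\rangle\!\rangle\le2A\varepsilon\kappa,\qquad E_0+\langle\!\langle\mathcal G_0\rangle\!\rangle\le2\varepsilon,\qquad\lambda\ge c_*\kappa/4.\tag{4.1}
$$

We choose $A$ large and then $\varepsilon_0$ small. Implicit constants in this section do not depend on $A$.

**Proposition 4.1.** *If (4.1) holds on $[0,t_*]$, then it holds there with right sides $A\varepsilon\kappa$, $\varepsilon$ and $c_*\kappa/2$. Moreover,*

$$
\|\tilde q\|_{X^1}+\|P_{\kappa^{-1/2}}\tilde q\|_{X^{17/16}}\lesssim\varepsilon .\tag{4.2}
$$

We first estimate the nonlinear terms. Equation (2.1) is (3.2) with $S=S_1+S_2+\mathcal N$, where

$$
S_1=\tilde h_zv+\partial_zh_*\,\partial_x(G_Y-G_*)f,\qquad S_2=\nu\partial_z\big((h^2-h_*^2)f_z\big).
$$

**Lemma 4.2.** *Under (4.1), we have $\Psi\lesssim\min(E,\mathcal G)$ and*

$$
\|S\|_W\lesssim\varepsilon^{1/2}(\mathcal G+\kappa\mathcal G_0),\qquad\|\partial_zJ\|_{W\ell}\lesssim(\kappa+\varepsilon)\mathcal G_0+\varepsilon^{1/2}\kappa^{-1}\mathcal G.
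$$

*Proof.* The bound on $\Psi$ is Lemma 2.2. It implies $K\Psi\le\kappa$, so the weight in $\mathcal G_0$ is moderate. The definition of $\sigma$ gives

$$
\|v\|_{W|k|^{1/2}\langle\xi\rangle^{1/2}}\lesssim\Psi,\qquad\|u\|_{W|k|}+\|v\|_{W\langle\xi\rangle}\lesssim\kappa^{-1/2}\Psi.\tag{4.3}
$$

From (2.9) and $\langle\xi\rangle\lesssim\ell(1+\kappa|\xi|)$ we obtain

$$
\Psi\|f\|_{W\Theta_0}\lesssim\varepsilon^{1/2}\mathcal G,\qquad\Psi\|\tilde q\|_{W\langle\xi\rangle}\lesssim\varepsilon\mathcal G+\varepsilon^{1/2}\kappa\mathcal G_0.\tag{4.4}
$$

Expand the derivatives in $\mathcal N$. On nonzero modes, $\Theta_0\ge\max(|\xi|,\kappa^{-1},\kappa^{-1/2}|k|)$. Hence (4.3), (2.6) and Lemma 2.2 give

$$
\|\mathcal N\|_W+\|S_1\|_W\lesssim\Psi\|f\|_{W\Theta_0}+\Psi\|\tilde q\|_{W\langle\xi\rangle}.
$$

Since $\langle\xi+\xi'\rangle\langle\xi'\rangle\lesssim\langle\xi\rangle^2+\langle\xi'\rangle^2$, we also have

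$$
\|S_2\|_W\lesssim\nu E_0\|f\|_{W\langle\xi\rangle^2}+\nu E\|\tilde q\|_{W\langle\xi\rangle^2}\lesssim\varepsilon\mathcal G+A\varepsilon\kappa\mathcal G_0 .
$$

With (4.4), this proves the bound on $S$.

For $J$, write $q_z=\partial_zq_*+\tilde q_z$ and use $\ell\le\kappa^{-1}$. The same product estimates give

$$
\|\partial_zJ\|_{W\ell}\lesssim\nu\|\tilde q\|_{W\ell\langle\xi\rangle}+\nu E_0\|\tilde q\|_{W\ell\langle\xi\rangle^2}+\kappa^{-1}\Psi\|f\|_{W\Theta_0}.
$$

Now use $\nu\langle\xi\rangle\le\kappa(\kappa+\nu\langle\xi\rangle^2)$ and (4.4). ∎

*Proof of Proposition 4.1.* **Step 1: the nonzero modes.** By Lemma A.2(i), the jumps of $f$ have norm at most $C\varepsilon\kappa$. Thus (3.8) and Lemma 4.2 give

$$
E+\langle\!\langle\mathcal G\rangle\!\rangle\le C\varepsilon\kappa+CA\varepsilon^{3/2}\kappa\le A\varepsilon\kappa.
$$

Also $\lambda\ge c_*\kappa-CA\varepsilon^{1/2}\kappa\ge c_*\kappa/2$. On every time interval $I$ of length at most $\kappa^{-1}$ we have

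$$
\int_I\Psi\,dt\lesssim A\varepsilon\kappa,\qquad\int_IE\Psi\,dt\lesssim A^2\varepsilon^2\kappa^2.\tag{4.5}
$$

Finally, (2.10) gives

$$
\|\tilde q\|_{w_R\langle\xi\rangle}\lesssim E_0\lesssim\varepsilon.\tag{4.6}
$$

**Step 2: the mean flow in $L^2$.** Return to the variable $y$. By (4.3), (2.10) and (4.6),

$$
\|\overline{uv}\|_{L^1}+\|\overline{v\omega}\|_{L^2\cap L^\infty}+\kappa\|\partial_y\overline{v\omega}\|_{L^2}\lesssim E\Psi .
$$

Since $\overline{v\omega}=-\partial_y\overline{uv}$, for $\theta>0$ we get

$$
\|\partial_ye^{\theta\partial_y^2}\overline{v\omega}\|_{L^2}\lesssim\min(\kappa^{-1},\theta^{-1/2},\theta^{-5/4})E\Psi,\qquad\|e^{\theta\partial_y^2}\overline{v\omega}\|_{L^\infty}\lesssim\min(1,\theta^{-1})E\Psi .
$$

Insert these bounds in $U-b=\int_0^te^{\nu(t-s)\partial_y^2}\overline{v\omega}\,ds$. Apply (4.5) on each interval where $n\kappa^2\le\nu(t-s)\le(n+1)\kappa^2$, and sum in $n$. This gives

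$$
\|U'-b'\|_{L^2}\lesssim A^2\varepsilon^2,\qquad\|U-b\|_{L^\infty}\lesssim A^2\varepsilon^2\log(2+\nu t).\tag{4.7}
$$

Now write $\tilde h=(U'-b')\circ Y+(b'\circ Y-b'\circ Y_*)$. The last term has $L^2$ norm at most $C\|b''\|_{L^2}\|U-b\|_{L^\infty}$, and $\|b''\|_{L^2}\lesssim\langle\nu t\rangle^{-1/4}$. Therefore $\|\tilde q\|_{L^2}\lesssim A^2\varepsilon^2$, uniformly in time. Splitting at frequency $\varepsilon^{-2/3}$ and using (4.6), we conclude that

$$
\|\tilde q\|_{X^{1/8}}\lesssim A^2\varepsilon^{3/2}.\tag{4.8}
$$

**Step 3: frequencies below $1/(2\kappa)$.** For dyadic $N\le\kappa^{-1}$, let

$$
\Omega_N=\{\xi:\ N/2\le|\xi|\le\min(N,1/(2\kappa))\}.
$$

On this set the distance to $\kappa^{-1}\mathbb Z$ is $|\xi|$, so $w_N\gtrsim N^{1/8}$. Hence

$$
\int_{\Omega_N}(a_{\partial_zJ}+\nu r_{\tilde q})\,d\xi\lesssim N^{7/8}\big(\|J\|_{w_N}+\nu\|\tilde q\|_{L^2}\big)\lesssim N^{7/8}\big(\nu A^2\varepsilon^{3/2}+E\Psi\big).
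$$

In the last inequality we used (4.6) and (4.8), with all norms taken for $R=N$.

By (4.5), the integral of the right side over a time interval of length $\kappa^{-1}$ is at most $CN^{7/8}A^2\varepsilon^{3/2}\kappa^2$. Apply (2.8) with $k=0$ to (2.2), and use $\sum_{n\ge0}e^{-cN^2\kappa^2n}\lesssim(N\kappa)^{-2}$. We obtain

$$
\int_{\Omega_N}a_{\tilde q}\,d\xi\lesssim A^2\varepsilon^{3/2}N^{-9/8}.
$$

Together with (4.6) and (4.8), this proves (4.2). The dyadic sum $\sum_N(1+R^{1/8}\min(1,N/R))N^{-1/8}$ is bounded independently of $R$. Thus, for every $R$,

$$
\int_{|\xi|\le1/(2\kappa)}W\ell\,a_{\tilde q}\,d\xi\lesssim A^2\varepsilon^{3/2}.\tag{4.9}
$$

**Step 4: all frequencies.** Multiply (2.8) for $\tilde q$ by $W\ell$. For $|\xi|\ge1/(2\kappa)$ and small $c_*$, we have $c\nu\xi^2-c_*\kappa^2\Theta\gtrsim\kappa+\nu\xi^2$. For the remaining frequencies we use (4.9). This gives

$$
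\frac d{dt}\int W\ell\,a_{\tilde q}\,d\xi+c\,\mathcal G_0\le C\|\partial_zJ\|_{W\ell}+CA^2\varepsilon^{3/2}\kappa .
$$

Insert Lemma 4.2 and absorb $(\kappa+\varepsilon)\mathcal G_0$. Since $\mathcal G_0\ge\kappa E_0$ and $c_1$ is small,

$$
E_0+\langle\!\langle\mathcal G_0\rangle\!\rangle\lesssim\varepsilon^{1/2}\kappa^{-1}\langle\!\langle\mathcal G\rangle\!\rangle+A^2\varepsilon^{3/2}\lesssim A^2\varepsilon^{3/2}.
$$

For small $\varepsilon_0$, the left side is at most $\varepsilon$. ∎

*Proof of Theorem 1.2.* There are finitely many quantities in (4.1). They are continuous in time, except that $E$ jumps by at most $C\varepsilon\kappa\le A\varepsilon\kappa/2$ at a kick. The bound $\|\tilde q\|_{L^\infty}\lesssim\varepsilon$ keeps $U'\ge c_m/2$, so the coordinates remain valid. By Proposition 4.1, (4.1) holds for all time. The estimates of the theorem follow from (4.1), (4.3), (4.5) and (4.7). ∎

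From now on, $A$ is included in the implicit constants.

## 5. The Reynolds stress

### 5.1. Definition and continuity

Fix a small $\varepsilon_1>0$. Call $Y$ *admissible* if $\|Y_z-q_*(\tau)\|_{X^1}\le\varepsilon_1$ for some $\tau\ge0$. Lemma 2.2 with $\kappa=0$ and $W=1$ shows that, for admissible $Y$ and $\check Y$,

$$
\begin{aligned}
\|\partial_xG_Yf\|_{X^{1/2}}+\|B_Yf\|_X&\lesssim\|f\|_\mu,\\
\|\partial_x(G_Y-G_{\check Y})f\|_X+\|(B_Y-B_{\check Y})f\|_X&\lesssim\|q-\check q\|_{X^1}\|f\|_\mu .
\end{aligned}\tag{5.1}
$$

Thus $-z\partial_x+B_Y$ generates a strongly continuous group $\mathcal S_Y(t)$ on the functions in $X$ with zero $x$-average.

Apply Proposition 3.2 with $\nu=0$ and $w=1$, and absorb $(B_Y-B_*)f$ by (5.1). By density, every solution of $f_t+zf_x-B_Yf=S$ in $X$ satisfies

$$
\sup_{t\ge0}\|f\|_X+\int_0^\infty\|f\|_\mu\,dt\lesssim\|f(0)\|_X+\int_0^\infty\|S\|_X\,dt.\tag{5.2}
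$$

The symmetry $(t,x)\mapsto(-t,-x)$ gives the same bound for negative times.

For $f^i=\mathcal S_Y(t)\phi^i$ and $v^i=\partial_xG_Yf^i$, define

$$
Q_Y(\phi^1,\phi^2)=\frac12\int_0^\infty\overline{v^1f^2+v^2f^1}\,dt.
$$

Write $Q_Y(\phi)=Q_Y(\phi,\phi)$ and $\mathcal Q[Y]=\mathbb E\,Q_Y(\Gamma_Yg)$. If $U=Y^{-1}$, then $F[U]\circ Y=h\,\mathcal Q[Y]$.

**Lemma 5.1.** *For admissible $Y$ and $\check Y$, the bilinear map $Q_Y:X\times X\to X$ is uniformly bounded, and*

$$
\|Q_Y-Q_{\check Y}\|_{X\times X\to X}+\|\mathcal Q[Y]-\mathcal Q[\check Y]\|_X\lesssim\|Y-\check Y\|_{X^2}.
$$

*If $\|Y_z-q_*(\tau)\|_{X^{17/16}}\le\varepsilon_1$, then $\|\mathcal Q[Y]\|_{X^{1/16}}\lesssim1$.*

*Proof.* Boundedness follows from (5.1) and (5.2). The difference $\mathcal S_Y\phi-\mathcal S_{\check Y}\phi$ solves the equation for $Y$ with source $(B_Y-B_{\check Y})\mathcal S_{\check Y}\phi$. So (5.1), (5.2) and Lemma A.2(ii) give the Lipschitz bounds.

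Under the last hypothesis, the proof of (5.2) also works with the slow weight $\langle\xi+kt\rangle^{1/16}$. This weight is submultiplicative up to a constant, and equals $\langle\xi\rangle^{1/16}$ on the zero mode. The last bound follows from (2.5) and Lemma A.2(ii). ∎

We can now verify (1.4). The linearized Euler equation gives

$$
\frac12\frac d{dt}\int\overline{u_g^2+v_g^2}\,dy=-\int U'\,\overline{u_gv_g}\,dy .
$$

By (5.1) and (5.2), $\Pi=\mathbb E\int_0^\infty\overline{u_gv_g}\,dt$ converges in $L^1$. With $f=\Gamma_Y\omega_g$, we have $\|(u_g,v_g)\|_{L^2}\lesssim\|f\|_\mu^{2/3}\|f\|_X^{1/3}$, which tends to zero along a sequence of times. Integrating in time proves (1.4).

### 5.2. A complete scattering event exerts no force

**Lemma 5.2.** *For admissible $Y$ and $f^i,v^i$ as above,*

$$
\int_{-\infty}^{\infty}\overline{v^1f^2+v^2f^1}\,dt=0\qquad\text{for every }z.
$$

*Proof.* The integral equals $\sum_{k\ne0}I_k$, where

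$$
I_k=\int_{\mathbb R}(v^1_kf^2_{-k}+f^1_kv^2_{-k})\,dt.
$$

By (5.1) and (5.2), $I_k$ is continuous and integrable in $z$. The operator $(\partial_zh\partial_z-k^2q)^{-1}$ is real and symmetric, so $\int I_k\,dz=0$. This holds for every pair of solutions.

Put $\zeta_k^i(t)=\int_{-\infty}^te^{iksz}v^i_k(s)\,ds$. The equation gives

$$
e^{iktz}f^i_k(t)=\Phi^i_k+h_z\zeta^i_k(t),
$$

where the incoming state $\Phi_k^i$ is independent of $t$. The integrand of $I_k$ is therefore a time derivative, and

$$
I_k=\big(\zeta_k^1\Phi^2_{-k}+\Phi^1_k\zeta^2_{-k}+h_z\zeta^1_k\zeta^2_{-k}\big)\big|_{t=+\infty}.
$$

Replace $f^1(t)$ by the solution $f^1(t+s)$. Both $\Phi^1_k$ and $\zeta^1_k(+\infty)$ are multiplied by $e^{-iksz}$; this is the intertwining property of the wave operator. Hence $\int e^{-iksz}I_k\,dz=0$ for all $s\in\mathbb R$, and so $I_k=0$. ∎

**Proposition 5.3.** *Let $\vartheta=|k|^{1/2}\langle\xi\rangle^{-1/2}$. For admissible $Y$,*

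$$
\|Q_Y(\phi^1,\phi^2)\|_{X^{-1/2}}\lesssim\|\phi^1\|_X\|\phi^2\|_\vartheta .
$$

*Proof.* Split $\phi^2$ into the parts with Fourier support in $k\xi\le0$ and in $k\xi>0$.

For the first part, let $f^0=\phi^2(x-tz,z)$. Its frequencies move away from zero, and $m(\xi/k)\lesssim\vartheta$ on the support of $[\phi^2]$. Therefore

$$
\sup_{t\ge0}\|f^0\|_{X^{-1/2}}+\int_0^\infty\|f^0\|_\mu\,dt\lesssim\|\phi^2\|_\vartheta .
$$

The difference $f^2-f^0$ has zero datum and source $B_Yf^0$. By (5.1) and (5.2),

$$
\sup_{t\ge0}\|f^2-f^0\|_X+\int_0^\infty\|v^2\|_X\,dt\lesssim\|\phi^2\|_\vartheta .
$$

This bounds the contributions of $v^2f^1$ and $v^1(f^2-f^0)$. For the remaining term, (2.5) gives $\|v^1f^0\|_{X^{-1/2}}\lesssim\|v^1\|_{X^{1/2}}\|f^0\|_{X^{-1/2}}$, and we integrate in time.

For the second part, Lemma 5.2 replaces $\int_0^\infty$ by $-\int_{-\infty}^0$. Its frequencies move away from zero as $t$ decreases, so the same argument applies. ∎

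## 6. The kinetic limit

We use the estimates of Section 4 with $R=1$, and take $\varepsilon_0$ small compared with $\varepsilon_1$. Put

$$
p=Y-Y_*,\qquad p^\sharp=P_{\kappa^{-1/2}}p,\qquad Y^\sharp=Y_*+p^\sharp,\qquad Y_j=Y^\sharp(t_j).
$$

By (4.2), both $Y$ and $Y^\sharp$ are admissible.

We have $p_t=-\nu\tilde h_z-\overline{vf}$. So (4.2) and (4.5) give $\|p(t)-p(t_j)\|_X\lesssim\kappa^2$ on $I_j=[t_j,t_{j+1}]$. Consequently, for $t\in I_j$,

$$
\|Y^\sharp(t)-Y_j\|_{X^2}\lesssim\kappa,\qquad\|p-p^\sharp\|_{X^1}\lesssim\kappa^{1/2},\qquad\|Y(t)-Y_j\|_{X^{3/2}}\lesssim\kappa^{1/4}.\tag{6.1}
$$

Also $\|p\|_{X^2}+\|p^\sharp\|_{X^{33/16}}\lesssim1$ for $\nu t\le T$.

### 6.1. Averaging

**Proposition 6.1.** *With probability at least $1-2\exp(-c_T\nu^{-1/2})$,*

$$
\sup_{t\le T/\nu}\Big\|\int_0^t\big(\overline{vf}-\varepsilon^2\nu\,\mathcal Q[Y^\sharp]\big)ds\Big\|_{X^{-1}}\lesssim\kappa^{1/4}.
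$$

*Proof.* **Step 1: one period.** Let $Q_j=Q_{Y_j}$, $h_j=1/\partial_zY_j$ and $v^j=\partial_xG_{Y_j}f$. In the interior of $I_j$, (2.1) reads $f_t+zf_x-B_{Y_j}f=S^j$, with

$$
S^j=\partial_z(h-h_j)\,v+\partial_zh_j\,(v-v^j)+\nu f_{xx}+\nu\partial_z(h^2f_z)+\mathcal N .
$$

By its definition, $Q_j(\phi)-Q_j(\mathcal S_{Y_j}(s)\phi)$ is the integral of $\overline{vf}$ along the linear flow over $[0,s]$. Duhamel's formula therefore gives

$$
\frac d{dt}Q_j(f)=-\overline{v^jf}+2Q_j(f,S^j).\tag{6.2}
$$

We estimate $S^j$ with the weight $\vartheta$. By (2.5), (4.3) and (6.1),

$$
\|\partial_z(h-h_j)\,v\|_\vartheta\lesssim\|h-h_j\|_{X^{1/2}}\|v\|_{|k|^{1/2}\langle\xi\rangle^{1/2}}\lesssim\kappa^{1/4}\Psi .
$$

Lemma 2.2 with the weight $\sigma_0$, together with (6.1), gives $\|v-v^j\|_{|k|^{1/2}}\lesssim\kappa^{1/4}\Psi$. This bounds the second term of $S^j$, since $\|\partial_zh_j\|_X\lesssim1$.

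For the other terms we use their divergence form, (2.10) and (4.3):

$$
\|\nu f_{xx}+\nu\partial_z(h^2f_z)\|_\vartheta\lesssim\nu\kappa^{-3/2}E,\qquad\|\mathcal N\|_\vartheta\lesssim\kappa^{-1/2}E\Psi .
$$

Since $E\lesssim\kappa$ and $\int_{I_j}\Psi\lesssim\kappa$, we get

$$
\int_{I_j}\big(\|S^j\|_\vartheta+\|v-v^j\|_X\big)dt\lesssim\kappa^{5/4}.
$$

Integrate (6.2) and apply Proposition 5.3. By Lemma 5.1 and (6.1), replacing $Q_j$ by $Q_{j+1}$ at the right endpoint costs $O(\kappa^3)$. Thus, in $X^{-1/2}$,

$$
\int_{I_j}\overline{vf}\,dt=Q_j(f(t_j^+))-Q_{j+1}(f(t_{j+1}^-))+O(\kappa^{9/4}).\tag{6.3}
$$

**Step 2: the kicks.** By (6.1) and Lemma A.2(ii), $f(t_j^+)=f(t_j^-)+\varepsilon\kappa\Gamma_{Y_j}g_j+O(\kappa^{3/2})$ in $X$. Hence

$$
Q_j(f(t_j^+))=Q_j(f(t_j^-))+\varepsilon^2\kappa^2\mathcal Q[Y_j]+d_j+O(\kappa^{5/2}),\tag{6.4}
$$

where

$$
d_j=2\varepsilon\kappa\,Q_j\big(f(t_j^-),\Gamma_{Y_j}g_j\big)+\varepsilon^2\kappa^2\big(Q_j(\Gamma_{Y_j}g_j)-\mathcal Q[Y_j]\big).
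$$

Both $Y_j$ and $f(t_j^-)$ depend only on the earlier kicks, and $\mathbb Eg_j=0$. So the $d_j$ are martingale differences in $L^2(\mathbb R)$, with $\|d_j\|_{L^2}\lesssim\kappa^2$.

We use Pinelis's inequality [P, Theorem 3.5]. For martingale differences in a Hilbert space with $\|d_j\|\le D$, it states that

$$
\mathbb P\Big(\max_{i\le n}\Big\|\sum_{j<i}d_j\Big\|\ge s\Big)\le2\exp\Big(-\frac{s^2}{2nD^2}\Big).
$$

Take $n=\lceil T\kappa^{-2}\rceil$ and $s=\kappa^{1/4}$. The exceptional probability is at most $2\exp(-c_T\kappa^{-3/2})$.

**Step 3: summation.** Insert (6.4) in (6.3) and sum over $j$. The terms $Q_j(f(t_j^-))$ telescope, and the errors add up to $O(\kappa^{1/4})$. The boundary term and the last incomplete period contribute $O(\kappa^2)$. By (6.1) and Lemma 5.1,

$$
\kappa^2\mathcal Q[Y_j]=\nu\int_{I_j}\mathcal Q[Y^\sharp]\,dt+O(\kappa^3).
$$

Since $L^2(\mathbb R)\subset X^{-1}$, the proposition follows. ∎

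### 6.2. Stability of the kinetic equation

We now use the time $\tau=\nu t$. Write the inverse of a profile as $Y_*+\varphi$. Then (1.3) becomes

$$
\partial_\tau\varphi=\mathcal K(\varphi):=\mathcal H(\varphi)-\varepsilon^2\mathcal Q[Y_*+\varphi],\qquad\mathcal H(\varphi)=-\partial_z\Big(\frac1{q_*+\varphi_z}-h_*\Big),\tag{6.5}
$$

with $\varphi(0)=0$. The uniqueness class in Theorem 1.3 is given by

$$
\varphi\in C([0,T];X^2),\qquad\sup_{\tau\le T}\|\varphi_z\|_{X^1}\le\varepsilon_1\tag{6.6}
$$

for every $T$. On this class, $\mathcal K$ is Lipschitz from $X^2$ to $X$.

**Lemma 6.2.** *Let $\varphi_1,\varphi_2$ satisfy (6.6), vanish at $\tau=0$, and solve $\partial_\tau\varphi_i=\mathcal K(\varphi_i)+e_i$. Then*

$$
\sup_{\tau\le T}\|\varphi_1-\varphi_2\|_X\lesssim\int_0^T\|e_1-e_2\|_X\,d\tau .
$$

*Proof.* Let $d=\varphi_1-\varphi_2$ and $h_i=1/(q_*+\partial_z\varphi_i)$. Then $\mathcal H(\varphi_1)-\mathcal H(\varphi_2)=\partial_z(h_1h_2d_z)$ and $\|h_1h_2-h_*^2\|_{X^1}\le C\varepsilon_1$. By Lemma 5.1,

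$$
\|d_\tau-\partial_z(h_*^2d_z)\|_X\le C(\varepsilon_1+\varepsilon^2)\|d\|_{X^2}+\|e_1-e_2\|_X,
$$

with $C$ independent of $T$. Integrate (2.8) in $\xi$, with $k=0$ and viscosity $1$. For small $\varepsilon_1$ and $\varepsilon_0$,

$$
\frac d{d\tau}\int a_d\,d\xi+c\|d\|_{X^2}\le C\|d\|_X+C\|e_1-e_2\|_X .
$$

Gronwall's inequality and (2.4) finish the proof. ∎

### 6.3. Proof of Theorem 1.3

On the event of Proposition 6.1,

$$
p(\tau)=\int_0^\tau\big(\mathcal H(p)-\varepsilon^2\mathcal Q[Y_*+p^\sharp]\big)d\tau'+\rho(\tau),\qquad\sup_{\tau\le T}\|\rho\|_{X^{-1}}\lesssim\kappa^{1/4}.
$$

Let $L=\kappa^{-1/16}$ and $\varphi^\nu=P_L(p-\rho)$. Since $p^\sharp$ is bounded in $X^{33/16}$,

$$
\|\varphi^\nu-p^\sharp\|_{X^2}\lesssim L^{-1/16}+L^3\kappa^{1/4}\lesssim\kappa^{1/256}.\tag{6.7}
$$

So $\varphi^\nu$ satisfies (6.6) for small $\nu$. It vanishes at $\tau=0$, and

$$
\partial_\tau\varphi^\nu=P_L\mathcal K(p^\sharp)+P_L\big(\mathcal H(p)-\mathcal H(p^\sharp)\big).
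$$

By (6.1), the last term is $O(L\kappa^{1/2})$ in $X$. By (4.2) and Lemma 5.1, $\mathcal K(p^\sharp)$ is bounded in $X^{1/16}$. Removing $P_L$ from the first term therefore costs $O(L^{-1/16})$. Using (6.7), we conclude that

$$
\sup_{\tau\le T}\|\partial_\tau\varphi^\nu-\mathcal K(\varphi^\nu)\|_X\lesssim\kappa^{1/256}.\tag{6.8}
$$

**Existence and uniqueness.** Take $\nu_n\to0$, and for each $n$ choose one realization in the event above. By (6.8) and Lemma 6.2, $\varphi^{\nu_n}$ converges in $C([0,T];X)$ to a limit $p^{\rm kin}$. By (6.7), the bound on $p^\sharp$ in $X^{33/16}$ and interpolation, it converges in $C([0,T];X^2)$.

Thus $p^{\rm kin}$ solves (6.5) in the class (6.6), where it is unique by Lemma 6.2. Since $T$ is arbitrary, it is global. As $X^2\subset C^2$, the inverse $U^{\rm kin}$ of $Y_*+p^{\rm kin}$ is a classical solution of (1.3).

**Convergence.** For any realization in the event, Lemma 6.2, (6.1), (6.7) and (6.8) give $\|p-p^{\rm kin}\|_X\lesssim\kappa^{1/256}$ on $[0,T]$. Both functions are bounded in $X^2$, so

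$$
\|p-p^{\rm kin}\|_{X^1}\lesssim\kappa^{1/512}.
$$

The maps $Y$ and $Y_*+p^{\rm kin}$ are uniformly bi-Lipschitz and have bounded second derivatives. Their inverses therefore satisfy

$$
\|U(t)-U^{\rm kin}(\nu t)\|_{W^{1,\infty}}\lesssim\kappa^{1/512}.
$$

Finally, the Biot–Savart kernel on nonzero modes is integrable, so $\|(u,v)\|_{L^\infty}\lesssim\|\omega\|_{L^\infty}\lesssim\kappa$. This proves the theorem with $\alpha=1/1536$. We have not tried to optimize this exponent. ∎

## Appendix A. Properties of the background flow and of the kicks

**Lemma A.1.** *There is $r_1>0$ such that, uniformly in $\tau\ge0$,*

$$
c_m\le h_*\le c_m^{-1},\qquad\|e^{r_1|D_z|}\partial_z(h_*^n)\|_{L^2}\le C_n\quad(n\in\mathbb Z),\qquad\|b''(\tau)\|_{L^2}\lesssim\langle\tau\rangle^{-1/4}.
$$

*Moreover $\partial_\tau Y_*=-\partial_zh_*$. In particular, $\partial_\tau Y_*$ and $\partial_\tau h_*$ are bounded in every $H^s$.*

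*Proof.* The heat flow preserves the bounds on $b'$ and does not increase $\|e^{r_0|D_y|}b''\|_{L^2}$. So $b(\tau)$ is holomorphic in a strip of fixed width, on which $b''$ is uniformly bounded and square integrable.

On a thinner strip, $\operatorname{Re}b'\ge c_m/2$. There $b$ is bi-Lipschitz, and its image contains a strip of fixed width. On that strip, $\partial_z(h_*^n)=n\big((b')^{n-2}b''\big)\circ Y_*$ is holomorphic and square integrable. The Paley–Wiener theorem gives the second bound.

The third bound follows from $b_{in}''\in L^1\cap L^2$. The identity follows by differentiating $b(\tau,Y_*)=z$. ∎

**Lemma A.2.** *Let $g$ satisfy the kick condition in Assumption 1.1.*

*(i) Let $W=w_R(\xi+kt_j)e^{\lambda\Theta}$ with $0\le\lambda\le c_*\kappa$. If $\nu$ and $\|q-q_*\|_W$ are small, then $\|\Gamma_Yg\|_W\lesssim1$.*

*(ii) For admissible $Y$ and $\check Y$, we have $\|\Gamma_Yg\|_{X^{1/16}}\lesssim1$ and $\|\Gamma_Yg-\Gamma_{\check Y}g\|_X\lesssim\|Y-\check Y\|_{X^1}$.*

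*Proof.* (i) Write $Y=Y^0+Y^1$ with $Y^1=\partial_z^{-1}(1-P_1)\tilde q$. Then $\|Y^1\|_W\lesssim\|\tilde q\|_W$ and $\partial_zY^0=q_*+P_1\tilde q$.

The function $Y^0$ is real on the real axis. On a strip of fixed width it is holomorphic and bi-Lipschitz, with image in $|\operatorname{Im}y|<r_0/2$. Cauchy's estimates and the Paley–Wiener theorem give, for some fixed $r_2>0$,

$$
\|e^{r_2(|D_x|+|D_z|)}(\partial_y^ng)(x,Y^0)\|_{L^2}\le C^{n+1}n! .
$$

Since $kt_j\in\kappa^{-1}\mathbb Z$,

$$
W\le2\langle\xi\rangle^{1/8}\exp\big(c_*(\kappa|\xi|+|k|^{1/2}+\kappa^{1/2}|k|)\big).
$$

Hence $\|(\partial_y^ng)(x,Y^0)\|_W\le C^{n+1}n!$ for small $\nu$. The Taylor series of $g(x,Y^0+Y^1)$ in $Y^1$ therefore converges in the algebra $\|\cdot\|_W$. Multiplication by $q$ is bounded in that norm, which proves (i).

(ii) For a uniformly bi-Lipschitz map $Z$, the sum $\sum_k\big(\|g_k\circ Z\|_{H^1}+\|g_k'\circ Z\|_{H^1}\big)$ is bounded. Since $H^1\subset X^{1/16}$ and multiplication by $q$ is bounded on $X^{1/16}$, the first estimate follows. The second follows from

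$$
\Gamma_Yg-\Gamma_{\check Y}g=(q-\check q)\,g(x,Y)+\check q\,(Y-\check Y)\int_0^1\partial_yg\big(x,\check Y+s(Y-\check Y)\big)ds
$$

and the algebra property of $X$. ∎

## References

[AB] R. Arbon and J. Bedrossian, *Stability of stochastically driven Couette flow in 2D with Navier boundary conditions at high Reynolds number via averaging principle*, arXiv:2506.08769.

[BM] J. Bedrossian and N. Masmoudi, *Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations*, Publ. Math. IHÉS 122 (2015).

[BMV] J. Bedrossian, N. Masmoudi and V. Vicol, *Enhanced dissipation and inviscid damping in the inviscid limit of the Navier–Stokes equations near the 2D Couette flow*, Arch. Ration. Mech. Anal. 219 (2016).

[BVW] J. Bedrossian, V. Vicol and F. Wang, *The Sobolev stability threshold for 2D shear flows near Couette*, J. Nonlinear Sci. 28 (2018).

[BNT] F. Bouchet, C. Nardini and T. Tangarife, *Kinetic theory of jet dynamics in the stochastic barotropic and 2D Navier–Stokes equations*, J. Stat. Phys. 153 (2013).

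[Cha] P.-H. Chavanis, *Kinetic theory of two-dimensional point vortices and fluctuation-dissipation theorem*, arXiv:2211.14353.

[Che] J.-Y. Chemin, *Le système de Navier–Stokes incompressible soixante dix ans après Jean Leray*, Sémin. Congr. 9, Soc. Math. France, 2004.

[CT] J. M. Combes and L. Thomas, *Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators*, Comm. Math. Phys. 34 (1973).

[D] T. H. Dupree, *Theory of phase space density granulation in plasma*, Phys. Fluids 15 (1972).

[FI] B. F. Farrell and P. J. Ioannou, *Structural stability of turbulent jets*, J. Atmos. Sci. 60 (2003).

[KS] S. Kuksin and A. Shirikyan, *Mathematics of Two-Dimensional Turbulence*, Cambridge University Press, 2012.

[LZ] H. Li and W. Zhao, *Asymptotic stability in the critical space of 2D monotone shear flow in the viscous fluid*, arXiv:2306.03555.

[MCS] J. B. Marston, E. Conover and T. Schneider, *Statistics of an unstable barotropic jet from a cumulant expansion*, J. Atmos. Sci. 65 (2008).

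[MRZ] N. Masmoudi, F. Raees and W. Zhao, *Stability of forced 2D Couette flow at high Reynolds number*, arXiv:2612.14574.

[MZ] N. Masmoudi and W. Zhao, *Stability threshold of two-dimensional Couette flow in Sobolev spaces*, Ann. Inst. H. Poincaré C 39 (2022).

[PSV] G. Papanicolaou, D. Stroock and S. R. S. Varadhan, *Martingale approach to some limit theorems*, Duke Univ. Math. Ser. III, 1977.

[P] I. Pinelis, *Optimum bounds for the distributions of martingales in Banach spaces*, Ann. Probab. 22 (1994).

[WZ] D. Wei and Z. Zhang, *Nonlinear enhanced dissipation and inviscid damping for the 2D Couette flow*, Tunis. J. Math. 5 (2023).

[WZZ] D. Wei, Z. Zhang and W. Zhao, *Linear inviscid damping for a class of monotone shear flow in Sobolev spaces*, Comm. Pure Appl. Math. 71 (2018).

[WB] E. Woillez and F. Bouchet, *Barotropic theory for the velocity profile of Jupiter turbulent jets: an example for an exact turbulent closure*, arXiv:1712.04638.
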